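\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Completeness of the Noncommutative Index]{Completeness of the Noncommutative Index
for Finite-Range and Mobility-Gapped Topological Insulators and Superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

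\begin{abstract}
We consider free fermions on $\ze^d$, $d\ge1$, in all ten symmetry classes, without translation
invariance or ergodicity, and prove that the noncommutative index of Katsura and Koma is a complete invariant.
Two gapped Hamiltonians of finite range have the same index if and only if they are joined by a path
along which each hopping amplitude is continuous, while the range, the norm and the gap obey uniform bounds.
No bands are added. We also determine all homotopy groups of the space of these Hamiltonians.
The classification persists when the range grows with the distance from the origin at any concave sublinear rate,
and it collapses at the linear rate. From this we deduce the periodic table for a mobility gap at the Fermi level:
two local Hamiltonians with weakly local Fermi projections have the same index if and only if they are joined
by a norm-continuous path of such Hamiltonians with uniform constants.
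\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Free-fermion systems fall into ten symmetry classes \cite{AZ}. To each class and each spatial dimension,
the periodic table \cite{Kitaev,RSFL} assigns one of the groups $0$, $\ze$, $2\ze$, $\ze_2$, which is meant to
list the topological phases. A disordered sample has no Brillouin zone, so its invariant must be defined in real space.
This was first achieved for the quantum Hall effect \cite{BVS,AG}.
Katsura and Koma \cite{KK} defined an index for every entry of the table by means of a pair of
projections \cite{ASS}, and proved that small symmetric perturbations do not change it. See also \cite{GSB}.
Their theorems leave two questions open.

The first is completeness: can two Hamiltonians with the same index be deformed into each other?
The K-theory of the Roe algebra gives a positive answer if one may add an unbounded number of
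bands per site \cite{Kubota,EM}. With a bounded number of bands and norm-continuous paths, there are many further
invariants \cite{Kubota,KKT}. The best result with a fixed number of bands is due to Chung and Shapiro \cite{CS1,CS3}.
They recover the table as the set of path components of the spectrally gapped Hamiltonians which are
``spherically local'' and ``bulk-non-trivial''. Spherical locality asks only that hopping between disjoint
closed cones be compact. Thus their theorem does not keep a path between two finite-range models short ranged.

The second question concerns strong disorder, where localized states fill the gap.
The resolvent bound assumed in \cite{KK} forces a spectral gap, by the Schur test, and it was noted in \cite{BSS}
that the stability argument does not cover the localization regime. In that regime, stability is known for
the Hall conductance \cite{EGS,Shapiro}, for the two-dimensional $\ze_2$ index as the Fermi level varies \cite{BSS},
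and, in every class, for the distribution of the index of a random family \cite{Stoiber}.
The classification in a mobility gap is left open in \cite{CS3}.

In this paper, we treat both questions in every class and dimension. We require of a path that each hopping
amplitude be continuous and that the bounds on locality and on the gap be uniform. Such a path can move a defect
to infinity, but it cannot change the index. We show that this freedom removes every invariant other than the index.
Our proof combines a Mayer--Vietoris argument and an Eilenberg swindle, in the manner of coarse geometry \cite{HRY,HR},
with two explicit paths. One translates a half-space to infinity, and the other brings empty layers in from infinity.
The idea behind them goes back to the contractibility argument of Dixmier and Douady \cite{DD} and to
Segal's configuration spaces \cite{Segal}. The proof works for hopping ranges that grow sublinearly,
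and this is what gives access to a mobility gap.

The paper is arranged as follows. Section~\ref{sec:model} describes the models and Sec.~\ref{sec:main} states the results.
The K-theory is computed in Sec.~\ref{sec:K}, and the added bands are removed in Sec.~\ref{sec:bands}.
In Sec.~\ref{sec:table} we identify the resulting invariant with the index.
Section~\ref{sec:mobility} treats the mobility gap, and Sec.~\ref{sec:counter} gives two counterexamples.
Appendices~\ref{app:mult} and \ref{app:weak} contain an algebraic check and a decay estimate.

\section{Tight-Binding Models on $\ze^d$}
\label{sec:model}

The Hilbert space is $\ell^2(\ze^d,\co^M)$, with $d\ge1$ and $M$ fixed. The matrix elements $b(x,y)$ of an
operator $b$ are $M\times M$ matrices. We write $|x|=\sum_j|x_j|$ and $\jb{x}=1+|x|$, and denote the unit vectors by $e_j$.
The Fermi level is zero.

\subsection{Symmetries}

Time reversal $\Theta$ and particle-hole conjugation $\Xi$ are antiunitary, and the chiral operator $S$ is
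a self-adjoint unitary. They act on $\co^M$, in the same way at each site. If $\Theta$ and $\Xi$ are both present, then
$S$ is a multiple of $\Theta\Xi$. The ten classes and their labels $s$ are
$$
\begin{array}{c|cc|cccccccc}
 &{\rm A}&{\rm AIII}&{\rm AI}&{\rm BDI}&{\rm D}&{\rm DIII}&{\rm AII}&{\rm CII}&{\rm C}&{\rm CI}\\ \hline
s&0&1&0&1&2&3&4&5&6&7\\
\Theta^2& & &+&+& &-&-&-& &+\\
\Xi^2& & & &+&+&+& &-&-&-
\end{array}
$$
and $S$ is present when $s$ is odd. The first two classes are called complex, and the others real.
We fix a class. A \emph{Hamiltonian} is a bounded self-adjoint operator which commutes with $\Theta$ and anticommutes
with $\Xi$ and $S$, whenever these are present. Throughout, we make the usual convention that an atomic insulator exists.

\begin{ass}
\label{ass:h}
There is a Hermitian matrix $h$ on $\co^M$ which has the symmetries of the class and satisfies $h^2=1$.
\end{ass}

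\subsection{Spectral Gap}

A \emph{scale} is a concave, nondecreasing, Lipschitz function $r:[0,\infty)\to[1,\infty)$. We write $r(x)=r(|x|)$.
The scale is \emph{sublinear} if $r(u)/u\to0$ as $u\to\infty$. Any other scale is comparable to $1+u$.
An operator $b$ has \emph{width} at most $L$ if
$$
b(x,y)=0\quad\mbox{whenever}\quad |x-y|>L\min\{r(x),r(y)\}.
$$
For $r=1$, this means that the hopping range is at most $L$.

For $L=1,2,\ldots$, let $\cI_r(L)$ be the set of Hamiltonians of width at most $L$ with $L^{-1}\le|H|\le L$.
We give it the topology of convergence of each matrix element. This coincides with the strong operator topology and
makes $\cI_r(L)$ compact. Let
$$
\cI_r:=\bigcup_L\cI_r(L)
$$
carry the inductive limit topology. In what follows, $T$ is a compact metrizable space.
A continuous map $T\to\cI_r$ is a family $H(t)$ with continuous matrix elements which lies in a single $\cI_r(L)$.
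We write $[T,\cI_r]$ for the set of homotopy classes of such maps.

\subsection{Mobility Gap}

Following \cite{ST,BSS}, we call a bounded set of operators \emph{weakly local} if there are $\nu\ge0$ and
constants $C_k$ such that all its members satisfy
\begin{equation}
\label{wloc}
\|b(x,y)\|\le C_k\jb{x}^\nu\jb{x-y}^{-k}\quad\mbox{for all }x,y\in\ze^d,\ k=1,2,\ldots.
\end{equation}
We call it \emph{local} if $\nu=0$ is possible. We apply the same words to a single operator.

A \emph{sign} of a Hamiltonian $H$ is a Hamiltonian $Q$ with $Q^2=1$ and $QH=|H|$.
It commutes with $H$ and equals $\sgn H$ on $(\ker H)^\perp$. The associated Fermi projection is $P_{\rm F}=(1-Q)/2$.

\begin{ass}[Mobility gap at the Fermi level]
\label{ass:mob}
The kernel of $H$ is finite dimensional, and $H$ has a weakly local sign.
\end{ass}

\begin{rem}
This is the rapid-decay form of the condition used in \cite{GS}. In \cite{EGS,BSS}, one asks for more.
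There, $H$ has a \emph{mobility gap on an interval} $\Delta\ni0$ if its eigenvalues in $\Delta$ have finite multiplicity
and $\{f(H):f\in B_1(\Delta)\}$ is weakly local. Here $B_1(\Delta)$ consists of the Borel functions with $|f|\le1$
that are constant on each side of $\Delta$. Anderson localization gives this with probability one \cite{AG,BSS}.
It implies Assumption~\ref{ass:mob} in the classes A, AI and AII, and in every class if $\ker H=\{0\}$.
\end{rem}

\section{Main Results}
\label{sec:main}

For a real $C^*$-algebra $B$, we write $K_p(B)$ for $KO_p(B)$ in a real class, and for the complex K-group of
$B\otimes\co$ in a complex class. We write $C(T)$ for the real-valued continuous functions on $T$.
The entries of the periodic table are listed in Table~\ref{table}. Each is isomorphic to $K_{s-d}(\re)$.

\begin{table}[h]
$$
\begin{array}{c|cc||c|cccccccc}
s-d \bmod 2&0&1&s-d\bmod 8&0&1&2&3&4&5&6&7\\ \hline
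\mbox{complex}&\ze&0&\mbox{real}&\ze&\ze_2&\ze_2&0&2\ze&0&0&0
\end{array}
$$
\caption{\sl The entry of the periodic table for the class $s$ in dimension $d$.}
\label{table}
\end{table}

We recall the index of \cite{KK}. Let $\gamma^{(j)}$ be the gamma matrices on $\co^{2^{\lfloor d/2\rfloor}}$,
with $\gamma^{(1)}=1$ if $d=1$. Fix $a\in\re^d\setminus\ze^d$, and let
$$
D:=\sum_{j=1}^d\frac{x_j-a_j}{|x-a|_2}\,\gamma^{(j)},
$$
where $|\cdot|_2$ is the Euclidean norm. Let $Q$ be a Hamiltonian such that $Q^2=1$ and $[Q,D]$ is compact. Set
\begin{equation}
\label{A}
A:=\begin{cases}
\frac12\gamma^{(d+1)}(DQD-Q), & \text{$d$ even (case I)};\\[2pt]
\frac12S(D-QDQ), & \text{$d$ and $s$ odd (case II)};\\[2pt]
\frac12(DQD-Q), & \text{$d$ odd, $s$ even (case III)}.
\end{cases}
\end{equation}
Note that $\frac12(DQD-Q)=P_{\rm F}-DP_{\rm F}D$. With $\mu(\lambda):=\dim\ker(A-\lambda)$, the index is
$$
\Ind Q:=\begin{cases}
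\frac12[\mu(1)-\mu(-1)], & \text{for the entries $\ze$ and $2\ze$};\\
\frac12\mu(1) \bmod 2, & \text{for the entries $\ze_2$ in cases I and II};\\
\mu(1)\bmod 2, & \text{for the entries $\ze_2$ in case III},
\end{cases}
$$
and it is zero for the entries $0$. For $H\in\cI_r$ with $r$ sublinear, we put $\Ind H:=\Ind(\sgn H)$.
Under Assumption~\ref{ass:mob}, we put $\Ind H:=\Ind Q$ for any weakly local sign $Q$.
Lemmas~\ref{lem:cont}, \ref{lem:weak} and \ref{lem:sign} show that these definitions make sense.

\subsection{Classification in a Spectral Gap}

\begin{thm}
\label{thm:gap}
Let $r$ be any sublinear scale, for example $r=1$.
\begin{enumerate}
\item[(i)] The index induces a bijection from the set of path components of $\cI_r$ onto the entry of Table~\ref{table}.
\item[(ii)] There is a bijection $[T,\cI_r]\cong K_{s-d}(C(T))$ which is natural in $T$. Moreover,
$$
\pi_k(\cI_r,H)\cong K_{s-d+k}(\re)\quad\mbox{for all }k\ge1\mbox{ and }H\in\cI_r.
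$$
\end{enumerate}
\end{thm}

Part (ii) is proved in Sec.~\ref{sec:bands}, and part (i) in Sec.~\ref{sec:table}.

\begin{rem}
(i) In contrast to \cite{CS3}, the path keeps the locality of its endpoints, and no hypothesis of bulk
non-triviality is needed. On the other hand, the paths of \cite{CS3} are norm continuous, and ours in general are not.
Norm continuity cannot be added to Theorem~\ref{thm:gap}. Already $H=1$ and $H=-1$ in class A show this.
\smallskip

\noindent
(ii) The groups in part (ii) are those of the classifying spaces proposed by Kitaev \cite{Kitaev}.
A related conjecture with finite symmetry groups is formulated in \cite{YQ}; we consider only the ten classes above.
For spin systems, see \cite{Kubota2}.
\end{rem}

\subsection{Classification in a Mobility Gap}

\begin{thm}
\label{thm:mob}
Let $H_0$ and $H_1$ be local Hamiltonians satisfying Assumption~\ref{ass:mob}. The following are equivalent,
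where each path $H_t$, $0\le t\le1$, consists of Hamiltonians and joins $H_0$ to $H_1$.
\begin{enumerate}
\item[(a)] $\Ind H_0=\Ind H_1$.
\item[(b)] There is a norm-continuous path such that the set $\{H_t\}$ is local, $\ker H_t=\{0\}$ for $0<t<1$,
and the set $\{\sgn H_t:0<t<1\}$ is weakly local.
\item[(c)] There is a strongly continuous path such that $H_t$ is invertible for $0<t<1$, and the sets $\{H_t\}$
and $\{\sgn H_t:0<t<1\}$ are weakly local.
\item[(d)] There are a strongly continuous path with $\dim\ker H_t<\infty$ for all $t$, and a weakly local set
which contains a sign of $H_t$ for a dense set of $t$.
\end{enumerate}
\end{thm}

The proof is given in Sec.~\ref{sec:mobility}. By Theorem~\ref{thm:gap} with $r=1$, every value in the table occurs.

\begin{rem}
(i) The implication (d)$\Rightarrow$(a) extends the robustness theorems of \cite{KK} to the localization regime.
It allows eigenvalues to cross the Fermi level. In the classes A, AI and AII, take $H_t=H-E_t$ with $E_t$ in a mobility gap $\Delta$.
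It follows that the index does not depend on the Fermi level in $\Delta$, in any dimension.
For $d=2$, this is due to \cite{EGS,BSS}.
\smallskip

\noindent
(ii) Suppose that $H_0$ and $H_1$ have trivial kernels and a mobility gap on $\Delta=(-\delta,\delta)$, $\delta\le1$.
Then our path in (c) keeps this mobility gap with uniform constants, but its Hamiltonians are only weakly local.
Our path in (b) is uniformly local, but it passes through compact operators, and we prove its localization only at the Fermi level.
We do not know whether a single path can be uniformly local and also keep a fixed interval $\Delta$.
\end{rem}

\subsection{Sharpness}

Neither the sublinearity in Theorem~\ref{thm:gap} nor the uniformity in Theorem~\ref{thm:mob} can be dropped.

\begin{thm}
\label{thm:sharp}
\begin{enumerate}
\item[(i)] If the scale $r$ is not sublinear, then $[T,\cI_r]$ is a single point for every $T$.
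\item[(ii)] In class AIII with $d=1$ and $M=2$, there is a norm-continuous path such that $\{H_t\}$ is local,
each $H_t$ has trivial kernel, each $\sgn H_t$ has finite range, and $\Ind H_0\ne\Ind H_1$.
\end{enumerate}
\end{thm}

The proof is given in Sec.~\ref{sec:counter}.

\section{K-Theory of Local Families}
\label{sec:K}

\subsection{The Algebra}

Fix a scale $r$ with Lipschitz constant $\Lambda$. A set of pairs $(x,y)$ is \emph{controlled} if
$|x-y|\le L\min\{r(x),r(y)\}$ on it for some $L$. If $|x-y|\le Lr(x)$, then $r(y)\le(1+\Lambda L)r(x)$.
Hence the composition of two controlled sets is controlled. For sublinear $r$, we also have
\begin{equation}
\label{reverse}
|x-y|\le Lr(x)\quad\Longrightarrow\quad r(x)\le C_L\,r(y).
\end{equation}
Indeed, for all but finitely many $x$ the hypothesis gives $|y|\ge|x|/2$, and then $r(y)\ge r(x)/2$ by concavity.

A \emph{controlled family} is a bounded family $b(t)$, $t\in T$, of operators on $\ell^2(\ze^d,\re)$ whose matrix elements
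are continuous in $t$ and vanish outside one controlled set. A controlled set has finite rows and columns.
So these families are strongly continuous and form a $*$-algebra. Its completion $\cA_T$ in the norm $\sup_t\|b(t)\|$
is a unital real $C^*$-algebra. For $Y\subset\ze^d$, let $\cA_T[Y]:=\chi_Y\cA_T\chi_Y$.

We call $\alpha\in K_p(\cA_T)$ \emph{removable} if some class in $K_p(\cA_{T\times[0,1]})$ restricts to $\alpha$ at $0$
and to zero at $1$. The removable classes form a subgroup.

We use the standard properties of K-theory \cite{HR,Schroeder}: homotopy invariance, stability, continuity under
direct limits, and the long exact sequence. The last gives, for closed ideals $I$ and $J$, the natural Mayer--Vietoris sequence
\begin{multline}
\label{MV}
K_p(I)\oplus K_p(J)\to K_p(I+J)\\ \to K_{p-1}(I\cap J)\to K_{p-1}(I)\oplus K_{p-1}(J).
\end{multline}

\subsection{Sweeping to Infinity}

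A \emph{sweep} of $Y$ in $Y'\subset\ze^d$ is a sequence of maps $f_n:Y\to Y'$, $n\ge0$, where $f_0$ is the inclusion, such that
\begin{enumerate}
\item[(S1)] for each controlled $E\subset Y\times Y$, the pairs $(f_n(x),f_n(y))$ with $(x,y)\in E$ and $n\ge0$ form a controlled set;
\item[(S2)] the pairs $(f_n(x),f_{n+1}(x))$ with $x\in Y$ and $n\ge0$ form a controlled set.
\end{enumerate}

\begin{lem}
\label{lem:sweep}
Let $(f_n)$ be a sweep of $Y$ in $Y'$.
\begin{enumerate}
\item[(i)] Suppose that each $f_n$ is injective and each site lies in only finitely many of the sets $f_n(Y)$.
Then the image of $K_p(\cA_T[Y])$ in $K_p(\cA_T)$ consists of removable classes.
\item[(ii)] Suppose that each site has at most $m$ preimages under $(x,n)\mapsto f_n(x)$.
Then the map $K_p(\cA_T[Y])\to K_p(\cA_T[Y'])$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $v_0,v_1$ be the standard basis of $\re^2$, indexed modulo $2$. For $\tau\in[n,n+1]$, put $\theta=\pi(\tau-n)/2$ and
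$$
V_\tau\delta_x:=\cos\theta\;\delta_{f_n(x)}\otimes v_n+\sin\theta\;\delta_{f_{n+1}(x)}\otimes v_{n+1},\quad x\in Y.
$$
This is an isometry. Define $\Psi(b)(t,\tau):=V_\tau b(t)V_\tau^*$ for $\tau<\infty$, and $\Psi(b)(t,\infty):=0$.
If $b$ is controlled, then the support of $\Psi(b)$ is controlled by (S1) and (S2).
Each matrix element vanishes for large $\tau$, so it is continuous at $\tau=\infty$.
Thus $\Psi$ is a $*$-homomorphism from $\cA_T[Y]$ to $M_2(\cA_{T\times[0,\infty]})$.
It is the corner inclusion at $\tau=0$ and is zero at $\tau=\infty$.

(ii) Lift $(x,n)\mapsto f_n(x)$ to an injection into $Y'\times\{1,\ldots,m\}$ which sends $(x,0)$ to $(x,1)$.
It defines an isometry $V:\ell^2(Y)\otimes\ell^2(\ze_{\ge0})\to\ell^2(Y')\otimes\re^m$.
By (S1), $\Phi(b):=V(b\otimes1)V^*$ is a $*$-homomorphism from $\cA_T[Y]$ to $M_m(\cA_T[Y'])$.
It is the orthogonal sum of the part $\Phi_0$ with $n=0$, which is the corner inclusion, and the part $\Phi_1$ with $n\ge1$.
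Let $W:=V(1\otimes{\rm shift})V^*$. By (S2), this partial isometry lies in $M_m(\cA_T[Y'])$.
Since $W^*W=\Phi(1)$ and $\Phi_1=W\Phi(\cdot)W^*$, the maps $\Phi$ and $\Phi_1$ agree on K-theory.
Hence $\Phi_*=\Phi_{0*}+\Phi_*$, and so $\Phi_{0*}=0$.
\end{proof}

\subsection{Half-Spaces}

In the rest of this section, $r$ is sublinear. For a set $\Gamma$ of signed coordinate functions $\pm x_j$, let
$$
Y_\Gamma(L):=\{x:\xi(x)\ge-Lr(x)\mbox{ for all }\xi\in\Gamma\},\qquad
I_\Gamma:=\overline{\bigcup_L\cA_T[Y_\Gamma(L)]}.
$$
A controlled neighborhood of $Y_\Gamma(L)$ lies in some $Y_\Gamma(L')$. Therefore $I_\Gamma$ is an ideal of $\cA_T$,
and $I_\Gamma I_{\Gamma'}\subset I_{\Gamma\cup\Gamma'}$. The intersection of two closed ideals is the closure of their product.
Using also $1=\chi_{\{x_k\ge0\}}+\chi_{\{x_k<0\}}$, we obtain
\begin{equation}
\label{ideals}
I_\Gamma\cap I_{\Gamma'}=I_{\Gamma\cup\Gamma'},\qquad I_\Gamma=I_{\Gamma\cup\{x_k\}}+I_{\Gamma\cup\{-x_k\}}.
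\end{equation}

\begin{lem}
\label{lem:half}
\begin{enumerate}
\item[(i)] For $\xi=\pm x_k$, the image of $K_p(I_{\{\xi\}})$ in $K_p(\cA_T)$ consists of removable classes.
\item[(ii)] If $\Gamma$ contains both $\xi=\pm x_k$ and $-\xi$, then the map $K_p(I_\Gamma)\to K_p(I_{\Gamma\setminus\{-\xi\}})$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
By reflection, we may take $\xi=x_k$. By continuity of K-theory, we may replace the domain by $K_p(\cA_T[Y])$,
where $Y=Y_{\{\xi\}}(L)$ in (i) and $Y=Y_\Gamma(L)$ in (ii). Let $x'$ be $x$ with its $k$-th coordinate set to zero.

(i) Take $f_n(x)=x+ne_k$. If $x_k\ge0$, then $r(x)\le r(f_n(x))$. If $x_k<0$, then $|x-x'|\le Lr(x)$,
and (\ref{reverse}) gives $r(x)\le Cr(x')\le Cr(f_n(x))$. This proves (S1), and (S2) is clear.
By sublinearity, $z-ne_k\notin Y$ for fixed $z$ and large $n$. Now Lemma~\ref{lem:sweep}(i) applies.

(ii) We move points in the direction $e_k$ with speed $r$. Set
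$$
g(u):=\int_0^u\frac{dv}{r(v)},\qquad F_n(u):=g^{-1}(g(u)+n).
$$
Then $F_n(u)\ge u$ and $F_n'(u)=r(F_n(u))/r(u)\ge1$. As a function of $g$, $\log r$ has slope in $[0,\Lambda]$. Therefore
\begin{equation}
\label{g}
|g(u)-g(v)|\le c\quad\Longrightarrow\quad|u-v|\le ce^{\Lambda c}\min\{r(u),r(v)\}.
\end{equation}
Let $f_0(x)=x$, and for $n\ge1$ let
$$
f_n(x):=x'+\bigl(\lfloor F_n(|x|)\rfloor-|x'|\bigr)e_k.
$$
The $k$-th coordinate is nonnegative, and $|f_n(x)|=\lfloor F_n(|x|)\rfloor\ge|x|$. The other coordinates are unchanged.
Hence $f_n$ maps $Y$ into $Y_{\Gamma\setminus\{-\xi\}}(L)$. Note also that $r(F_n(|x|))\le(1+\Lambda)r(f_n(x))$.

Suppose that $|x-y|\le L'\min\{r(x),r(y)\}$. Then $|g(|x|)-g(|y|)|\le L'$, and so
$|g(F_n(|x|))-g(F_n(|y|))|\le L'$. For $n\ge1$, (\ref{g}) gives
\begin{align*}
|f_n(x)-f_n(y)|&\le2|x-y|+\bigl|F_n(|x|)-F_n(|y|)\bigr|+1\\
&\le C\min\{r(f_n(x)),r(f_n(y))\},
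\end{align*}
with $C$ independent of $n$. This is (S1). Property (S2) follows from (\ref{g}) with $c=1$.
For its step $n=0$, we also use $|x_k|\le Lr(x)$.

It remains to count the solutions of $f_n(x)=z$ with $n\ge1$. We have $x'=z'$. By (\ref{reverse}),
$$
0\le g(|x|)-g(|z'|)\le|x_k|/r(x')\le C.
$$
Moreover, $g(|z|)\le g(|x|)+n\le g(|z|)+1$. So $n$ lies in an interval of length $C+1$ determined by $z$.
Given $n$, the integer $|x|$ is determined, because $F_n'\ge1$. This fixes $x$ up to the sign of $x_k$.
Thus Lemma~\ref{lem:sweep}(ii) applies.
\end{proof}

\subsection{The Boundary Map}

Let $\Gamma_k:=\{\pm x_j:j>k\}$ and $\cJ_k:=I_{\Gamma_k}$. Then $\cJ_d=\cA_T$.
By sublinearity, the sets $Y_{\Gamma_0}(L)$ are finite. They exhaust $\ze^d$, so $\cJ_0$ is the tensor product of $C(T)$
with the compact operators. Splitting $\cJ_k$ along $x_k=0$ as in (\ref{ideals}), we obtain from (\ref{MV}) a map
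$\partial_k:K_p(\cJ_k)\to K_{p-1}(\cJ_{k-1})$. The composition
$$
\partial:=\partial_1\cdots\partial_d:K_p(\cA_T)\to K_{p-d}(C(T))
$$
is natural in $T$.

\begin{prop}
\label{prop:boundary}
The map $\partial$ is onto, and its kernel is the subgroup of removable classes.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:half}(ii), the last arrow of (\ref{MV}) vanishes. Hence each $\partial_k$ is onto.
For the same reason, if $\xi=\pm x_j$ with $j<k$, then the boundary map
\begin{equation}
\label{partialxi}
K_p(\cJ_k\cap I_{\{\xi\}})\to K_{p-1}(\cJ_{k-1}\cap I_{\{\xi\}})
\end{equation}
is onto. By naturality, it is compatible with $\partial_k$.

Let $N_k\subset K_*(\cJ_k)$ be the sum of the images of $K_*(\cJ_k\cap I_{\{\xi\}})$ over $\xi=\pm x_1,\ldots,\pm x_k$.
We show by induction that $\ker(\partial_1\cdots\partial_k)\subset N_k$. The case $k=0$ is trivial.
Let $\alpha$ lie in this kernel. By the induction hypothesis, $\partial_k\alpha\in N_{k-1}$.
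Lifting each summand through (\ref{partialxi}), we find $\beta\in N_k$ with $\partial_k\beta=\partial_k\alpha$.
By (\ref{MV}), $\alpha-\beta$ is a sum of classes from $\cJ_k\cap I_{\{x_k\}}$ and $\cJ_k\cap I_{\{-x_k\}}$.
Hence $\alpha\in N_k$.

By Lemma~\ref{lem:half}(i), every class in $N_d$ is removable. Conversely, $\partial$ kills removable classes,
because it is natural and $K_*(C(T))$ is homotopy invariant.
\end{proof}

\section{Fixed Number of Bands}
\label{sec:bands}

Unless stated otherwise, the scale $r$ in this section is arbitrary.
Let $\cI_r^{(q)}$ be defined like $\cI_r$, with $\co^M$ replaced by $(\co^M)^q$.

\subsection{Empty Layers from Infinity}

\begin{prop}
\label{prop:bands}
Let $q\ge2$ and $\epsilon_2,\ldots,\epsilon_q\in\{\pm1\}$. The map
$$
\Sigma H:=H\oplus\epsilon_2h\oplus\cdots\oplus\epsilon_qh
$$
induces a bijection $[T,\cI_r]\to[T,\cI_r^{(q)}]$.
\end{prop}

\begin{proof}
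A \emph{layer} is a hyperplane $x_1=i$. A \emph{slot} is one copy of $\co^M$ at one site.
A slot is \emph{vacant} if it is decoupled from the others and carries $\pm h$.
Consider disjoint blocks of slots, each of diameter less than $q$ and each containing a vacant slot.
Permuting the slots within the blocks does not change the homotopy class of a family.
Indeed, after a harmless change of sign on a vacant slot, each permutation matrix has determinant one.
We join it to the identity by real rotations and conjugate with them.
This preserves the spectrum and the symmetries, and it moves no site by more than $q$.

Let $G$ be a family in $\cI_r^{(p)}$, for any $p\ge1$. For $n\ge0$, put
$$
\phi_n(i):=\begin{cases}i,&|i|\le n;\\ \sgn(i)\,[n+q(|i|-n)],&|i|>n.\end{cases}
$$
Define $G_n$ by moving the layer $i$ of $G$ to $\phi_n(i)$. Each gap that opens has $q-1$ layers.
Fill them, from left to right, with vacant slots carrying $\epsilon_2h,\ldots,\epsilon_qh$.
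The maps $\phi_n$ are $q$-Lipschitz, and $|\phi_n(i)|\ge|i|$. So the widths of the $G_n$ are uniformly bounded.

Divide each of the regions $x_1>n$ and $x_1<-n$ into groups of $q$ consecutive layers.
In $G_n$, each group consists of $q-1$ vacant layers and, at its outer end, one layer of $G$.
The cyclic permutation which brings that layer to the inner end turns $G_n$ into $G_{n+1}$.
We thus obtain a family $G_\tau$, $\tau\in[0,\infty)$, with uniform bounds on the width, the norm and the gap.
For $\tau\ge n$, it agrees with $G$ on $|x_1|\le n$. Hence it extends continuously to $G_\infty=G$,
and $G$ is homotopic to $G_0$.

For a family $G$ in $\cI_r^{(q)}$, define $\Pi G$ in $\cI_r$ by moving the $j$-th copy of the layer $i$ to the
layer $qi+j-1$. This operation preserves homotopies. For $G=H$ with $p=1$, we have $G_0=\Pi\Sigma H$,
so $\Pi\Sigma H$ is homotopic to $H$. For $p=q$, exchange the copy $k$ of the layer $qi+j-1$ with the copy $j$ of
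the layer $qi+k-1$, for all $i$ and $1\le j<k\le q$. This block permutation turns $G_0$ into $\Sigma\Pi G$.
So $\Sigma\Pi G$ is homotopic to $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}(ii)}

For a unital real $C^*$-algebra $B$, let $\cG_q(B)$ be the set of invertible self-adjoint elements of
$B\otimes_\re\End((\co^M)^q)$ which have the symmetries of the class. We use the following description of K-theory
\cite{vanDaele,Kellendonk,BL}:
\begin{quote}
The direct limit of $\pi_0(\cG_{2m}(B))$ under $G\mapsto G\oplus h\oplus(-h)$ is a group under direct sum,
and it is naturally isomorphic to $K_s(B)$.
\end{quote}
We write $[G]$ for the class of $G\in\cG_{2m}(B)$, and $[H]:=[H\oplus(-h)]$ for $H\in\cG_1(B)$.
The controlled elements of $\cG_q(\cA_T)$ are exactly the continuous maps $T\to\cI_r^{(q)}$.
They are dense, since symmetrizing an approximant keeps it controlled.

\begin{lem}
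\label{lem:classes}
The map $H\mapsto[H]$ induces a bijection from $[T,\cI_r]$ onto the quotient of $K_s(\cA_T)$ by the removable classes.
\end{lem}

\begin{proof}
A homotopy of families in $\cI_r^{(q)}$ is an element of $\cG_q(\cA_{T\times[0,1]})$.
So the classes of its endpoints differ by a removable class, and the map is well defined.
We use Proposition~\ref{prop:bands} with $q=2m$ and the signs $-,+,\ldots,+,-$, for which $[\Sigma H]=[H]$.
Every class is $[G]$ for some controlled $G$, and $G$ is homotopic to some $\Sigma H$. Hence the map is onto.

Suppose that $[H_0]-[H_1]$ is removable. Adding the constant class $[H_1]$, we obtain a controlled
$G\in\cG_{2m}(\cA_{T\times[0,1]})$ whose restrictions satisfy $[G|_i]=[H_i]$ for $i=0,1$.
After enlarging $m$, we can join $G|_i$ to $\Sigma H_i$ by a norm-continuous path in $\cG_{2m}(\cA_T)$.
We replace this path by a nearby polygon with controlled vertices, which is a homotopy in $\cI_r^{(2m)}$.
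Thus $\Sigma H_0$ and $\Sigma H_1$ are homotopic. By Proposition~\ref{prop:bands}, so are $H_0$ and $H_1$.
\end{proof}

Now let $r$ be sublinear. By Lemma~\ref{lem:classes} and Proposition~\ref{prop:boundary}, the map $H\mapsto\partial[H]$
is a natural bijection $[T,\cI_r]\to K_{s-d}(C(T))$.

Restriction from $\mathbb{S}^k\times\mathbb{S}^1$ to $\mathbb{S}^k\vee\mathbb{S}^1$ is onto in K-theory.
Hence every map $\mathbb{S}^k\vee\mathbb{S}^1\to\cI_r$ extends to the product, by the homotopy extension property.
This means that $\pi_1$ acts trivially on $\pi_k$. So $\pi_k(\cI_r,H)$ is the set of free homotopy classes of spheres in
the component of $H$. Subtracting $\partial[H]$ identifies this set with $K_{s-d}(C_0(\re^k))=K_{s-d+k}(\re)$.
The identification is additive, by naturality for the pinch map $\mathbb{S}^k\to\mathbb{S}^k\vee\mathbb{S}^k$. \qed

\section{Periodic Table}
\label{sec:table}

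In this section, $r$ is sublinear. We use the following facts from \cite[Secs.~4.1, 5.1 and 6]{KK}.
They are algebraic consequences of the symmetries and of the compactness of $A$.
\begin{enumerate}
\item[(F1)] One has $\mu(\lambda)=\mu(-\lambda)$ for $0<\lambda<1$. In cases I and II, the numbers $\mu(\pm1)$ are even.
For the entries $2\ze$, the index is even.
\item[(F2)] For the entries $\ze_2$, one has $\mu(1)=\mu(-1)$. For these entries and $0<\lambda<1$, the number $\mu(\lambda)$
is divisible by $4$ in cases I and II, and by $2$ in case III.
\end{enumerate}
A short verification of the last statement is given in Appendix~\ref{app:mult}.

\subsection{Continuity of the Index}

\begin{lem}
\label{lem:cont}
Let $G\in\cG_q(\cA_T)$ and $Q=\sgn G$. Then $[Q(t),D]$ is compact, and $\Ind Q(t)$ is locally constant in $t$.
\end{lem}

\begin{proof}
We first use a standard estimate from coarse geometry. Let $b$ be a controlled family, let $\varepsilon>0$, and let
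$\varphi(x)=(x_j-a_j)/|x-a|_2$. By sublinearity, there is a cofinite set $Y$ such that
$|\varphi(x)-\varphi(y)|\le\varepsilon$ on the support of $b':=\chi_Yb\chi_Y$.
Let $p_n$ be the projection onto the sites with $\lfloor\varphi/\varepsilon\rfloor=n$. Then
$$
\Bigl[\sum_nnp_n,\,b'\Bigr]=\sum_np_{n+1}b'p_n-\sum_np_nb'p_{n+1},
$$
which has norm at most $2\|b\|$. Hence $\|[\varphi,b']\|\le4\varepsilon\|b\|$.
The family $b-b'$ is a finite matrix which is continuous in $t$.
Therefore $[\varphi,b(t)]$ is compact and norm continuous. By density, this holds for all $b\in\cA_T$.

By the functional calculus, $Q\in\cG_q(\cA_T)$. So $[Q(t),D]$ is compact and norm continuous, and $Q(t)$ is strongly continuous.
Since $DQD-Q=D[Q,D]$ and $D-QDQ=Q[Q,D]$, the compact operator $A(t)$ of (\ref{A}) is norm continuous.
Given $t_0$, choose $\lambda_0\in(0,1)$ such that $\pm\lambda_0$ are not eigenvalues of $A(t_0)$.
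The total multiplicities in $(\lambda_0,1]$ and in $[-1,-\lambda_0)$ are constant near $t_0$.
By (F1) and (F2), they determine the index.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}(i)}

Let $T$ be a point, and write $\cA=\cA_T$. The index is additive under direct sums and vanishes on $\pm h$.
By Lemma~\ref{lem:cont}, it defines a homomorphism on $K_s(\cA)$ which kills the removable classes.
By Proposition~\ref{prop:boundary}, it factors as $\psi\circ\partial$, where $\psi$ maps $K_{s-d}(\re)$ to the entry of
Table~\ref{table}. These two groups are isomorphic and cyclic, so $\psi$ is bijective if it is onto.
By part (ii), it therefore suffices to find a Hamiltonian whose index generates the entry.

We may use any fiber which satisfies Assumption~\ref{ass:h}. Indeed, the symmetry operators on such a fiber are determined by
its dimension, up to phases and unitary equivalence. After adding on-site Hamiltonians, the fiber becomes $(\co^M)^{2m}$.

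Let $n=\lceil d/2\rceil$. On the fiber $\co^{2^n}$, consider the lattice Dirac model
$$
H_{\rm D}(k):=\sum_{j=1}^d\gamma^{(j)}\sin k_j+\gamma^{(2n+1)}\Bigl(d-1+\sum_{j=1}^d\cos k_j\Bigr),
$$
with $S=\gamma^{(2n)}$ if $d$ is odd. It is gapped, and $\gamma^{(2n+1)}$ serves as $h$.
The normalized coefficient vector is a map from the torus to $\mathbb{S}^d$. It meets the south pole only at
$k=(\pi,\ldots,\pi)$, and regularly there, so its degree is $\pm1$.
By \cite[Secs.~4.3 and 5.3]{KK}, the integer-valued index equals the degree up to sign. This settles the complex classes.

By \cite[Sec.~6.1 and Appendix~A]{KK}, there is an antiunitary $c$ on $\co^{2^n}$ with
$$
c\gamma^{(j)}=(-1)^{n+1}\gamma^{(j)}c\quad(j\le2n),\qquad c\gamma^{(2n+1)}=(-1)^n\gamma^{(2n+1)}c,
$$
and $c^2=+1,-1,-1,+1$ for $n\equiv1,2,3,4$ modulo $4$. It follows that $cH_{\rm D}=(-1)^nH_{\rm D}c$.
For $d\equiv1,\ldots,8$, this places $H_{\rm D}$ in BDI, D, DIII, AII, CII, C, CI, AI, respectively, that is, in the class
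$s\equiv d$. This settles the entries $\ze$. Next, take $H_{\rm D}\otimes1$ on $\co^{2^n}\otimes\co^2$, and tensor the antiunitary
symmetries with an antiunitary of square $-1$. The class becomes $d+4$ and the index $\pm2$. This settles the entries $2\ze$.

For the entries $\ze_2$, let $N:=\mu(1)+\mu(-1)$. In all three cases $A^2=1-\frac14(QD+DQ)^2$,
so $N=\dim\ker(QD+DQ)$ does not depend on the class. By (F2), the index is $N/4$ modulo $2$ in cases I and II,
and $N/2$ modulo $2$ in case III. By (F1), $N\equiv2$ modulo $4$ for $H_{\rm D}$.

Two operations raise $s$ by one. If $s$ is odd, we forget $S$ and one of $\Theta,\Xi$. This leaves $N$ unchanged.
If $s$ is even, we pass to $H\otimes\sigma_3$, extend the antiunitary symmetry by complex conjugation on $\co^2$, and take
$S$ to be the appropriate one of the Pauli matrices $\sigma_1,\sigma_2$. This doubles $N$.
Apply these operations twice in succession to $H_{\rm D}$.
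For odd $d$, we get $N\equiv2$ modulo $4$ in the class $d+1$ (case III), and $N\equiv4$ modulo $8$ in the class $d+2$ (case II).
For even $d$, we get $N\equiv4$ modulo $8$ in both classes. In each case the index is one. \qed

\section{Homotopy Argument in a Mobility Gap}
\label{sec:mobility}

We call a scale \emph{subpolynomial} if $r(u)\le C_\varepsilon(1+u)^\varepsilon$ for every $\varepsilon>0$.
For such a scale, a bounded set of operators of bounded width is weakly local, with $\nu=1$.
Let $b^{(L)}$ be the truncation of $b$ to width $L$, obtained by deleting the other matrix elements.
The truncation of a Hamiltonian is a Hamiltonian. The next lemma is proved in Appendix~\ref{app:weak}.

\begin{lem}
\label{lem:weak}
Let $\mathcal{B}$ be a weakly local set of self-adjoint operators.
\begin{enumerate}
\item[(i)] There is a subpolynomial scale such that $\|b-b^{(L)}\|\le C'_kL^{-k}$ for all $b\in\mathcal{B}$, $L\ge1$ and $k\ge1$.
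\item[(ii)] If $|b|\ge\delta>0$ for all $b\in\mathcal{B}$, then $\{\sgn b:b\in\mathcal{B}\}$ is weakly local.
\end{enumerate}
\end{lem}

By (i), a weakly local family of self-adjoint operators with continuous matrix elements lies in
$\cA_T\otimes\End(\co^M)$ for some subpolynomial scale.

\begin{lem}
\label{lem:sign}
If $\dim\ker H<\infty$, then all weakly local signs of $H$ have the same index.
\end{lem}

\begin{proof}
Let $Q$ and $Q'$ be two such signs, and choose a scale for both. Their difference has finite rank,
so they have the same image in $\cG_1(\cA/\cJ_0)$. By exactness, $[Q]-[Q']$ comes from $K_s(\cJ_0)$.
Since $\cJ_0\subset I_{\{x_1\}}$, it is removable by Lemma~\ref{lem:half}(i). The index kills removable classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mob}]
Each of (b) and (c) clearly implies (d).

(d)$\Rightarrow$(a). Fix $\nu$ and $C_k$ for the weakly local set in (d).
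Let $\cQ$ be the set of all Hamiltonians $Q$ with $Q^2=1$ which satisfy (\ref{wloc}) with these constants.
On $\cQ$, convergence of matrix elements implies strong convergence, because each column has a uniformly small tail.
Hence $\cQ$ is compact and metrizable. Applying Lemmas~\ref{lem:weak}(i) and \ref{lem:cont} with $T=\cQ$,
we see that the index is locally constant on $\cQ$. In particular, it takes finitely many values there.

The path $H_t$ is bounded and strongly continuous, and hence so is $|H_t|$. Therefore
$$
\Omega:=\{(t,Q)\in[0,1]\times\cQ:QH_t=|H_t|\}
$$
is compact. Its projection to $[0,1]$ is closed and dense, so it is all of $[0,1]$.
For each value $j$, the set of $t$ such that $(t,Q)\in\Omega$ for some $Q$ of index $j$ is closed.
By Lemma~\ref{lem:sign}, these finitely many sets are disjoint. They cover $[0,1]$, so only one is nonempty. This gives (a).

(a)$\Rightarrow$(c). Let $Q_0$ and $Q_1$ be weakly local signs of $H_0$ and $H_1$.
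By Lemma~\ref{lem:weak}(i), there are a subpolynomial scale $r$ and an $L$ with $\|Q_i-Q_i^{(L)}\|\le1/2$.
Then $Q_i^{(L)}\in\cI_r$. By Lemma~\ref{lem:cont}, the index is constant on the segment from $Q_i$ to $Q_i^{(L)}$.
So Theorem~\ref{thm:gap}(i) joins $Q_0^{(L)}$ to $Q_1^{(L)}$ in $\cI_r$.
Adding the two segments, we obtain a strongly continuous path from $Q_0$ to $Q_1$ which is weakly local and uniformly gapped.
Let $Q_t$ be its sign. This path is strongly continuous, and it is weakly local by Lemma~\ref{lem:weak}(ii).

For (c), we follow the segment from $H_0$ to $Q_0$, then the path $Q_t$, and then the segment from $Q_1$ to $H_1$.
On the two segments,
$$
Q_i[(1-\tau)H_i+\tau Q_i]=(1-\tau)|H_i|+\tau,
$$
so for $\tau>0$ the Hamiltonian is invertible and has the sign $Q_i$.

(a)$\Rightarrow$(b). Let $\nu>0$ be an exponent in (\ref{wloc}) for the set $\{Q_t\}$.
Let $w$ be multiplication by $\jb{x}^{-\nu}$, and set
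\begin{equation}
\label{hatH}
\hat H_t:=\tfrac12(Q_tw+wQ_t).
\end{equation}
This is a Hamiltonian. It is norm continuous in $t$, because $w$ is compact and $Q_t$ is strongly continuous and self-adjoint.
Applying (\ref{wloc}) to both $(x,y)$ and $(y,x)$, we get
$$
\|\hat H_t(x,y)\|=\tfrac12\bigl(\jb{x}^{-\nu}+\jb{y}^{-\nu}\bigr)\|Q_t(x,y)\|\le C_k\jb{x-y}^{-k}.
$$
So the set $\{\hat H_t\}$ is local. Moreover,
$$
Q_t\hat H_t=\hat H_tQ_t=\tfrac12(w+Q_twQ_t)
$$
is positive and injective. Hence $\ker\hat H_t=\{0\}$ and $\sgn\hat H_t=Q_t$.
Likewise, $(1-\tau)H_i+\tau\hat H_i$ has trivial kernel and the sign $Q_i$ for $0<\tau\le1$.
These two segments and the path $\hat H_t$ give (b).
\end{proof}

\begin{rem}
We justify the claim about $\Delta=(-\delta,\delta)$ made after Theorem~\ref{thm:mob}. Let $f\in B_1(\Delta)$.
On the two segments in (c), $f(H_t)=\tilde f(H_i)$ with $\tilde f(\lambda)=f((1-\tau)\lambda+\tau\sgn\lambda)$,
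and $\tilde f\in B_1(\Delta)$ because $\delta\le1$. In between, $f(Q_t)$ is a bounded linear combination of $1$ and $Q_t$.
So all the operators $f(H_t)$ form a weakly local set.
\end{rem}

\section{Counterexamples}
\label{sec:counter}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(i) We may take $r(u)=1+u$. Let $f_0(x)=x$, and let $f_n(x)=2^{n-1}(2x+e_1)$ for $n\ge1$.
These maps are injective, and $|f_n(x)|\ge2^{n-2}\jb{x}$ for $n\ge1$.
Property (S1) follows from $|f_n(x)-f_n(y)|=2^n|x-y|$. Property (S2) follows from $|f_1(x)-x|\le\jb{x}$ and $f_{n+1}=2f_n$ for $n\ge1$.
By Lemma~\ref{lem:sweep}(i) with $Y=\ze^d$, every class is removable. Now apply Lemma~\ref{lem:classes}.

(ii) Let $u_n$ be the cyclic shift on $\{-n,\ldots,n\}$, extended by the identity on the rest of $\ze$.
Then $u_n^{-1}u_{n+1}$ is a $3$-cycle of the sites $n$, $n+1$, $-n-1$.
Joining it to the identity by rotations of these three sites, we obtain a path of unitaries $u_\tau$, $\tau\in[0,\infty)$.
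It starts at $u_0=1$ and converges strongly to the bilateral shift $u_\infty$, and the adjoints converge as well. Let
$$
S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q_\tau=\begin{pmatrix}0&u_\tau^*\\u_\tau&0\end{pmatrix},
$$
and define $\hat H_\tau$ by (\ref{hatH}) with $w=e^{-|x|}$. As before, $\hat H_\tau$ is norm continuous on $[0,\infty]$,
has trivial kernel, and has the sign $Q_\tau$, which is of finite range.
For $\tau\in[n,n+1]$, a nonzero matrix element with $|x-y|>1$ has $|x|,|y|\in\{n,n+1\}$.
Hence $\|\hat H_\tau(x,y)\|\le e^{1-|x-y|/2}$ for all $\tau$. Finally, $A=0$ at $\tau=0$.
At $\tau=\infty$, $A$ is plus or minus a projection of rank two, so the index is $\pm1$.
\end{proof}

\appendix

\section{Multiplicities for the $\ze_2$ Entries}
\label{app:mult}

Let $Z:=(QD+DQ)/2$. It commutes with $Q$ and $D$, and $A^2=1-Z^2$.
For $0<\lambda<1$, put $z=\sqrt{1-\lambda^2}$ and $E_\pm:=\ker(Z\mp z)$. By (F1),
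$$
2\mu(\lambda)=\dim E_++\dim E_-.
$$
On $E_+$, the operators $D$ and $R:=(Q-zD)/\lambda$ are anticommuting self-adjoint unitaries.
So $\dim E_+$ is twice the dimension of $E_+\cap\ker(D-1)$.

By \cite[Sec.~6.1]{KK}, the auxiliary space of $D$ carries an antiunitary $c$ with $cD=\epsilon Dc$ and the following signs:
$$
\begin{array}{c|cccccccc}
d\bmod8&1&2&3&4&5&6&7&8\\ \hline
\epsilon&+&+&-&-&+&+&-&-\\
c^2&+&+&-&-&-&-&+&+
\end{array}
$$
There is an operator which commutes with one of $Q,D$ and anticommutes with the other.
In case I it is $\gamma^{(d+1)}$, and in case II it is $S$. The $\ze_2$ entries of case III are D, AII, C, AI for
$d\equiv1,3,5,7$, and there it is $\Xi\otimes c$ or $\Theta\otimes c$.
This operator exchanges $E_+$ and $E_-$. Hence $\mu(\lambda)=\dim E_+$, which is even.

In cases I and II, the $\ze_2$ entries have $\Theta^2=-1$ for $d\equiv1,2$, $\Xi^2=-1$ for $d\equiv3,4$,
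$\Theta^2=+1$ for $d\equiv5,6$, and $\Xi^2=+1$ for $d\equiv7,8$.
Let $U=\Theta\otimes c$ if $\epsilon=+1$, and $U=\Xi\otimes c$ if $\epsilon=-1$. Then
$$
UQ=\epsilon QU,\qquad UD=\epsilon DU,\qquad U^2=-\epsilon.
$$
Thus $U$ (if $\epsilon=+1$) or $URD$ (if $\epsilon=-1$) is an antiunitary on $E_+$ which commutes with $D$ and has square $-1$.
By Kramers' theorem, $E_+\cap\ker(D-1)$ has even dimension. So $4$ divides $\mu(\lambda)$.

\section{Proof of Lemma~\ref{lem:weak}}
\label{app:weak}

(i) We may assume that $\nu>0$ and $C_j\ge1$ in (\ref{wloc}). Set
$$
r(u):=\inf_{j\ge2\nu}C_j^{1/j}(1+u)^{2\nu/j}.
$$
This function is concave, nondecreasing and subpolynomial, and $r\ge1$. It is Lipschitz because $r(u)\le r(0)(1+u)$.

If $|x-y|>r(x)$, then $|x-y|^j>C_j\jb{x}^{2\nu}$ for some $j$, and so $\|b(x,y)\|\le\jb{x}^{-\nu}$.
Multiplying this by (\ref{wloc}) with $2k$ in place of $k$, we obtain
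$$
\|b(x,y)\|\le C_{2k}^{1/2}\jb{x-y}^{-k}.
$$
By self-adjointness, the same bound holds if $|x-y|>r(y)$.
So all nonzero matrix elements of $b-b^{(L)}$ obey this bound and have $|x-y|>L$. The Schur test gives (i).

(ii) Take the scale from (i). For $L$ larger than some $L_0$, the spectra of $b$ and $b^{(L)}$ lie in a fixed set
$\{\delta/2\le|\lambda|\le C\}$. The contour-integral formula for the sign gives
$$
\|\sgn b-\sgn b^{(L)}\|\le C''_kL^{-k}.
$$
On that set, $\sgn\lambda=\lambda(\lambda^2)^{-1/2}$ is approximated within $Ce^{-\kappa n}$ by polynomials of degree at most $n$,
for some $\kappa>0$. One may truncate a binomial series.

Let $R=|x-y|>0$ and $\rho=r(|x|+R)$. Consider a chain of nonzero matrix elements of $b^{(L)}$ from $x$ to $y$.
Until it reaches distance $R$ from $x$, each step has length at most $L\rho$. So it has at least $R/(L\rho)$ steps.
Polynomials in $b^{(L)}$ of smaller degree therefore vanish at $(x,y)$, and
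$$
\|(\sgn b)(x,y)\|\le C''_kL^{-k}+Ce^{-\kappa R/(L\rho)}.
$$
We choose $L=(R/\rho)^{1/2}$ if this exceeds $L_0$, and otherwise use $\|\sgn b\|=1$.
For every $k$, the matrix element is then bounded by a constant times $(\rho/R)^k$.
Since $r$ is subpolynomial, $\rho^k$ is at most a constant times $\jb{x}(1+R)$.
This proves (\ref{wloc}) with $\nu=1$, uniformly in $b$. \qed

\end{document}
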